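\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{definition}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}

\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tV}{\tilde V}
\newcommand{\tU}{\tilde U}

\title{Borel summability of perturbative algebraic quantum field theory in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

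\begin{document}
\maketitle

\begin{abstract}
Perturbative algebraic quantum field theory (pAQFT) builds interacting fields on curved spacetimes from Bogoliubov's $S$-matrix, a formal power series that diverges for the $\ph^4$ interaction. We prove that in two dimensions this series is Borel summable, on every globally hyperbolic spacetime and in the representation of every quasifree Hadamard state. The Borel sum is holomorphic in the whole lower half-plane of the coupling constant. If the interaction is switched on and off in a piecewise monotone way, the sum has a unitary boundary value at every positive coupling, however large. These unitaries satisfy causal factorisation exactly and generate a causal net of $C^*$-algebras. The formal series therefore determines a non-perturbative quantum field theory. The proof uses no Wick rotation, and no symmetry or analyticity of the background.
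\end{abstract}

\tableofcontents

\section{Introduction}

Perturbative algebraic quantum field theory constructs interacting fields on an arbitrary globally hyperbolic spacetime. Its basic object is Bogoliubov's $S$-matrix
\begin{equation}\label{formalS}
 \mathbf S(V)=\sum_{n=0}^\infty\frac{(-i\lambda)^n}{n!}\,T_n(V),
\end{equation}
where $T_n(V)$ is the time-ordered product of $n$ copies of a compactly supported local interaction $V$. The local algebras of the interacting theory are obtained from \eqref{formalS} through its causal factorisation property. The construction goes back to Epstein and Glaser \cite{EG} and was brought to its present form in \cite{BF,HW,BDF}; a textbook account is \cite{Rejzner}.

Hawkins, Rejzner and Visser \cite{HRV} recently re-examined the spaces in which the coefficients of such series live. They showed that the microcausal functionals fail to form an algebra, and replaced them by the equicausal functionals, which include all Wick polynomials. This secures the algebraic framework order by order. It leaves the older question of whether the series as a whole defines anything when $\lambda$ is a number.

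For the sine-Gordon model in its finite regime the series converges, on Minkowski space \cite{BR,BFR} and on de Sitter space \cite{CFM}. For $\ph^4$ it diverges already in two dimensions \cite{Jaffe}, and the most one can hope for is Borel summability. In flat space this is known for the ground state energy with a spatial cutoff \cite{Simon70} and, at weak coupling, for the Schwinger functions \cite{EMS,MS} and for the mass and scattering matrix \cite{EE}. Those results depend on a time-independent Hamiltonian or on a Euclidean continuation, and a general spacetime offers neither. Directly in real time, Borel summability was proved by Albeverio and Mazzucchi for anharmonic oscillators with finitely many degrees of freedom \cite{AM05,AM09}, and by Ginibre and Velo for the semiclassical expansion of non-relativistic bosons with a bounded pair potential \cite{GV}. There are also constructions of $P(\ph)_2$ models that bypass the series, including some with variable coefficients \cite{Dimock,Schlegelmilch} and on de Sitter space \cite{BJM}. To our knowledge, no divergent series of pAQFT has been summed on a general curved spacetime.

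In this paper we sum the series \eqref{formalS} for quartic interactions with non-negative leading coefficient, on every two-dimensional globally hyperbolic spacetime. We work in the Fock space of an arbitrary quasifree Hadamard state. For $\psi$ in a dense domain, the Borel transform
\begin{equation}\label{borel}
 B(\tau)\psi=\sum_{n=0}^\infty\frac{(-\tau)^n}{(n!)^2}\,T_n(V)\psi
\end{equation}
converges for small $\tau$ and continues analytically along the positive axis, where it grows more slowly than any exponential. Thus the Borel sum
\begin{equation}\label{laplace}
 S(V;\lambda)\psi=\frac1{i\lambda}\int_0^\infty e^{i\tau/\lambda}B(\tau)\psi\,d\tau
\end{equation}
exists whenever $\Im\lambda<0$ (Theorem \ref{summable}). The physical couplings lie on the boundary of this half-plane. Under a mild condition on the switching of the interaction, we show that \eqref{laplace} has a \emph{unitary} boundary value at \emph{every} $\lambda>0$ (Theorem \ref{unitary}). These unitaries obey causal factorisation (Theorem \ref{causal}), so the usual definition of the interacting net applies to them and now produces $C^*$-algebras. On Minkowski space they reproduce the Glimm--Jaffe dynamics, at arbitrary coupling.

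With finitely many degrees of freedom, $\Im\lambda<0$ makes the Schr\"odinger equation dissipative, because the potential is bounded below. A Wick-ordered quartic interaction is not bounded below. In imaginary time this is overcome by the smoothing effect of the free semigroup \cite{Nelson66}, which the real-time evolution lacks. Our substitute is a comparison of two rates. If the particle number is cut off at $m$, then the evolution can amplify a vector by at most $\exp(C\log^2m)$. On the other hand, the quartic term controls conjugation by an exponential weight in the particle number, in the manner of Combes and Thomas \cite{CT}, so the amplitude for reaching the cutoff carries a factor $\exp(-m^{1/4})$. The cutoff can therefore be removed, uniformly up to the real axis. A half-plane is just enough for the Nevanlinna--Sokal theorem. To prove unitarity, we regard $\Im\lambda$ as a vanishing viscosity and compare with a regularised unitary evolution, which we control by an energy estimate.

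Section \ref{background} fixes the setting and recalls the facts we need about Wick polynomials and Borel summation. Borel summability is proved in Section \ref{complex}, unitarity in Section \ref{real}, and causal factorisation in Section \ref{nets}. Section \ref{outlook} discusses the limits of the results. Proofs of the free field estimates are collected in the appendix.

\section{Background}\label{background}

The material in this section is standard, or a routine adaptation of standard material to curved spacetime. We set $\hbar=1$. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Hadamard representations}

Let $M$ be a connected, two-dimensional, globally hyperbolic spacetime, and let $P$ be its wave operator plus a smooth real potential of any sign. By \cite{BS}, $M$ has a \textbf{splitting}: an identification with $\R\times\Sigma$, where $\Sigma$ is $\R$ or $\R/2\pi\Z$, such that each $\{t\}\times\Sigma$ is a Cauchy surface and the metric is a positive multiple of $dt^2-c^{-2}dx^2$. The equation $P\ph=0$ then reads
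\begin{equation}\label{eom}
 \dot\ph=c\pi,\qquad \dot\pi=(c\ph')'-q\ph,
\end{equation}
with smooth real functions $c(t,x)>0$ and $q(t,x)$. We put $J_\pm=\pi\pm\ph'$.

Let $\Delta^+$ be the two-point function of a quasifree Hadamard state. We use the Hadamard condition in its position space form; see \cite{Radzikowski} for its relation to wavefront sets. Thus $\Delta^+$ is smooth at spacelike separated pairs, and near the diagonal
\begin{equation}\label{hadamard}
 \Delta^+(p,p')=-\frac1{4\pi}\,(1+d^+d^-r)\bigl(\log(0+id^+)+\log(0+id^-)\bigr)+w .
\end{equation}
Here $r$ and $w$ are smooth, and $d^\pm=x^\pm(p)-x^\pm(p')$ for local null coordinates $x^\pm$ that increase towards the future, with $\pm x^\pm$ increasing in $x$.

The GNS space is a Fock space $\sH$ over a one-particle space $\hh$, with vacuum $\Omega$ and number operator $N$. By \eqref{eom}, the field can be smeared at a sharp time with $f\in C_c^\infty(\Sigma)$:
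\[
 \ph(t,f)=a(K_t\bar f)+a^*(K_tf),\qquad K_tf=\ph(t,f)\Omega\in\hh .
\]
The vector $K_tf$ is smooth in $t$, and $\ph,\pi$ satisfy the equal-time commutation relations. By a \textbf{coherent vector} we mean $e^{i\ph(f)}\Omega$ with real $f\in C_c^\infty(M)$. Coherent vectors are total in $\sH$ and belong to the space of analytic vectors for $N$,
\[
 \sA=\bigcup_{s>0}D(e^{sN}).
\]
Write $\Gamma_t(x,y)=\Delta^+(t,x;t,y)$ and $e_k(x)=e^{ikx}/\sqrt{2\pi}$. The following lemma, like the two in the next subsection, is proved in Appendix \ref{appendix}.

\begin{lemma}\label{freefield}
The kernel $\Gamma_t$ is real and symmetric, and for $(t,x,y)$ in a compact set
\[
 |\Gamma_t|\le C\bigl(1+\bigl|\log|x-y|\bigr|\bigr),\qquad |\nabla_{x,y}\Gamma_t|\le C|x-y|^{-1},\qquad|\partial_t\Gamma_t|\le C .
\]
If $\psi$ is coherent and $\vartheta\in C_c^\infty(M)$, then, uniformly in $t$,
\begin{equation}\label{annihilating}
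 \|J_\pm(t,\vartheta e_{\pm k})\psi\|\le C(1+k)^{-1}\qquad\text{for }k\ge0 .
\end{equation}
\end{lemma}

In particular, $K_t$ is bounded from $L^2(I)$ to $\hh$ for compact $I\subset\Sigma$, locally uniformly in $t$.

\subsection{Local interactions}

A reference for this subsection is \cite{Simon74}.

\begin{definition}
An \textbf{interaction} is a functional
\[
 V(\ph)=\int\sum_{n=0}^4g_n(t,x)\,\ph(t,x)^n\,dt\,dx
\]
with real, bounded, measurable, compactly supported coefficients. It is \textbf{stable} if $|g_n|\le Cg_4$ for all $n$.
\end{definition}

We have absorbed the volume density into the $g_n$; stability does not depend on the splitting. The main example is $\int g\ph^4$ with $g\ge0$. The lower order terms accommodate double wells and changes of Wick ordering, in particular the locally covariant ordering. We always arrange that $\supp V\subset[0,T]\times\Sigma$.

For an integer $\kappa\ge2$, divide $\Sigma$ into intervals $I_l$ of length $2\pi/\kappa$, and choose $\rho_l\in C_c^\infty(I_l)$ with $0\le\rho_l\le\kappa$ and $\int\rho_l=1$. For $x\in I_l$ put
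\[
 \ph_\kappa(t,x)=\ph(t,\rho_l),\qquad h_\kappa(t,x)=K_t\rho_l,\qquad\gamma_\kappa=\|h_\kappa\|^2 .
\]
With Wick ordering relative to $\Omega$, define
\[
 V_\kappa(t)=\int\sum_ng_n(t,x)\,{:}\ph_\kappa(t,x)^n{:}\,dx .
\]
This is a polynomial in finitely many commuting fields.

\begin{lemma}\label{wick}
On compact sets, $\gamma_\kappa\le C\log\kappa$ and $|\partial_t\gamma_\kappa|\le C$. There are symmetric operators $V(t)$ on $D(N^2)$ such that, uniformly in $t$,
\begin{equation}\label{Nestimate}
 \|V(t)(N+1)^{-2}\|\le C,\qquad\|(V(t)-V_\kappa(t))(N+1)^{-2}\|\le C\kappa^{-1/10}.
\end{equation}
Moreover, along $\kappa=2^j$, the functions $\ip{h_\kappa(p)}{h_\kappa(p')}$ converge to $\Delta^+$ in $L^r_{\rm loc}(M^2)$ for every $r<\infty$.
\end{lemma}

Each of these operators is a sum of nine parts, which change the particle number by $d=-4,\dots,4$ and separately satisfy \eqref{Nestimate}. Conjugation by $e^{sN}$ multiplies the $d$'th part by $e^{sd}$. Hence \eqref{Nestimate} survives this conjugation for $|s|\le1$, and
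\begin{equation}\label{scale}
 \|e^{s'N}V(t)e^{-sN}\|\le C(s-s')^{-2}\qquad\text{for }0\le s'<s\le1 .
\end{equation}

We also need Nelson's bound \cite{Nelson66} in the following form, where $y_-=\max(-y,0)$.

\begin{lemma}\label{nelson}
If $V$ is stable, then $V_\kappa(t)\ge-C\log^2\kappa$, and for $0<\delta\le1$
\[
 V_\kappa(t)_-\le\delta N+C\log^2(2/\delta)
\]
as forms. The constants are independent of $\kappa,t,\delta$, and depend on $V$ only through a compact set containing its support, a bound on $g_4$, and its stability constant.
\end{lemma}

\subsection{The formal \texorpdfstring{$S$}{S}-matrix}

By \eqref{scale}, the operators
\[
 T_n(V)=n!\int_{t_1<\dots<t_n}V(t_n)\cdots V(t_1)\,dt_1\cdots dt_n
\]
map $\sA$ to itself. By Wick's theorem and Lemma \ref{wick}, their matrix elements between coherent vectors are the usual sums over graphs. The lines are Feynman propagators, which lie in every $L^r_{\rm loc}$ and satisfy $\Delta^F(p,p')=\Delta^+(p,p')$ for $p\notin J^-(p')$. No graph needs renormalisation. For smooth coefficients, the $T_n(V)$ thus represent the time-ordered products of pAQFT, and we define $\mathbf S(V)$ by \eqref{formalS}.

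The graph expansion has two further consequences. First, $T_n(V)$ does not depend on the splitting. Second, let $Q\subset M$ be a measurable \textbf{past set}, meaning $J^-(Q)\subset Q$, and let $V^-$ and $V^+$ be the restrictions of $V$ to $Q$ and to its complement. Then
\begin{equation}\label{formalfactor}
 \mathbf S(V)=\mathbf S(V^+)\,\mathbf S(V^-)
\end{equation}
as formal series. These identities extend from coherent vectors to $\sA$, because all the operators involved have adjoints defined on $\sA$.

\subsection{Borel summation}

We use the theorem of Nevanlinna and Sokal \cite{Sokal}. Its proof, by contour integration, applies unchanged to functions with values in a Hilbert space.

\begin{prop}\label{sokal}
Let $f$ be holomorphic on the disc $\Re(1/z)>1/R$, and suppose that there
\[
 \Bigl\|f(z)-\sum_{k<n}f_kz^k\Bigr\|\le A\sigma^nn!\,|z|^n\qquad\text{for all }n\ge0 .
\]
Then $B(\tau)=\sum f_n\tau^n/n!$ converges for $|\tau|<1/\sigma$, extends holomorphically to a neighbourhood of $[0,\infty)$, and is $O(e^{\tau/R})$ on that half-line. On the disc, $f(z)=z^{-1}\int_0^\infty e^{-\tau/z}B(\tau)\,d\tau$. In particular, $f$ is determined by the $f_n$.
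\end{prop}

\section{The \texorpdfstring{$S$}{S}-matrix at complex coupling}\label{complex}

In this section $V$ is any stable interaction. Let $\Pi_m$ be the projection onto $N\le m$. We begin with an inequality for a single mode.

\begin{lemma}\label{onemode}
Let $X=a(e)+a^*(e)$ with $\|e\|\le1$, and let $p(y)=y^4+\sum_{n\le3}b_ny^n$ with real $|b_n|\le b$. Let $m\ge1$, $|s|\le m^{-3/4}$ and $\Re z\ge m^{-1/4}|z|$. Then every unit vector $\psi\in\Pi_m\sH$ satisfies
\[
 \Re\bigl(z\ip{\psi}{e^{sN}p(X)e^{-sN}\psi}\bigr)\ge-C\Re z,
\]
where $C$ depends only on $b$.
\end{lemma}

\begin{proof}
Put $\eta=m^{-1/4}$ and $r=\|X^2\psi\|$, so that $\|X\psi\|\le r^{1/2}$. We have
\[
 X_s:=e^{sN}Xe^{-sN}=X+D,\qquad D=(e^{-s}-1)a(e)+(e^s-1)a^*(e).
\]
Here $\|D\Pi_{m+1}\|\le C|s|\sqrt m\le C\eta$, and $[X,D]$ is a scalar of modulus at most $C\eta$. Since $X_s^2-X^2=2DX+D^2+[X,D]$, it follows that
\[
 \|(X_s-X)\psi\|\le C\eta,\qquad\|(X_s^2-X^2)\psi\|\le C\eta(1+r)^{1/2}.
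\]
The same bounds hold for $X_{-s}$, which is the adjoint of $X_s$ on finite particle vectors. For $n\le4$ write $n=j+k$ with $j,k\le2$. Then
\[
 \ip\psi{X_s^n\psi}=\ip{X_{-s}^j\psi}{X_s^k\psi}=\ip\psi{X^n\psi}+O\bigl(\eta(1+r)^{3/2}\bigr).
\]
The number $\ip\psi{X^n\psi}$ is real. It equals $r^2$ for $n=4$ and has modulus at most $(1+r)^{3/2}$ for $n\le3$. As $\eta|z|\le\Re z$, the quantity to be estimated is at least
\[
 \Re z\,\bigl(r^2-C(1+r)^{3/2}\bigr)\ge-C\Re z.\qedhere
\]
\end{proof}

The operators $V^m(t)=\Pi_mV(t)\Pi_m$ are bounded. For $0\le t'\le t\le T$, let $U_m(t,t';\lambda)$ be the solution of
\[
 \partial_tU_m=-i\lambda V^m(t)U_m,\qquad U_m(t',t';\lambda)=1,
\]
given by its convergent Dyson series. It is entire in $\lambda$, commutes with $\Pi_m$, and is the identity on $N>m$. Differential equations in $t$ are understood in integrated form. For $\Im\lambda<0$ we write
\[
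 \eps=-\Im\lambda,\qquad m_\lambda=\bigl\lceil2(|\lambda|/\eps)^4\bigr\rceil .
\]

\begin{prop}\label{weighted}
There is a constant $C$ such that, for $\Im\lambda<0$, $m\ge m_\lambda$ and $|s|\le m^{-3/4}$,
\[
 \|e^{sN}U_m(t,t';\lambda)e^{-sN}\|\le\exp(C\eps\log^2m).
\]
\end{prop}

\begin{proof}
Put $z=i\lambda$, so that $\Re z=\eps\ge m^{-1/4}|z|$. Take $\kappa=m^{30}$ and $L=C\log\kappa\ge\max(1,\gamma_\kappa)$. Undoing the Wick ordering and using stability, we find at each point $(t,x)$
\begin{equation}\label{rescaled}
 \sum_ng_n\,{:}\ph_\kappa^n{:}=g_4L^2\,p\bigl(\ph_\kappa/\sqrt L\bigr),
\end{equation}
where $p$ is a monic real quartic with uniformly bounded coefficients. Apply Lemma \ref{onemode} with $e=h_\kappa/\sqrt L$ and integrate over $x$. For unit $\psi\in\Pi_m\sH$ this gives
\[
 \Re\bigl(z\ip\psi{e^{sN}V_\kappa(t)e^{-sN}\psi}\bigr)\ge-C\eps\log^2m .
\]
By \eqref{Nestimate}, replacing $V_\kappa(t)$ with $V(t)$ changes the left side by at most $C|z|m^2\kappa^{-1/10}=C|z|/m\le C\eps$. The bounded generator $-ze^{sN}V^m(t)e^{-sN}$ therefore has real part at most $C\eps\log^2m$, and Gr\"onwall's inequality finishes the proof.
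\end{proof}

This bound diverges with $m$, but more slowly than the weight grows. That allows us to remove the cutoff. Put $\|\psi\|_*=\|\exp(N^{1/4})\psi\|$, which is finite on $\sA$.

\begin{prop}\label{limit}
For $\psi\in\sA$ and $\Im\lambda<0$, the limit $U(t,t';\lambda)\psi=\lim_mU_m(t,t';\lambda)\psi$ exists and is holomorphic in $\lambda$. It lies in $D(N^2)$ and solves $\partial_tU\psi=-i\lambda V(t)U\psi$. For $|\lambda|\le R$ and $m\ge m_\lambda$,
\begin{equation}\label{limitbounds}
 \|(N+1)^2(U-U_m)\psi\|\le C_R\,e^{-m^{1/4}/2}\|\psi\|_*,\qquad\|U\psi\|+\|U_m\psi\|\le C_R\|\psi\|_* .
\end{equation}
The adjoints $U_m^*$ converge on $\sA$, with the same bounds, to an operator $U^\dagger$. It solves $\partial_{t'}U^\dagger\psi=-i\bar\lambda V(t')U^\dagger\psi$.
\end{prop}

\begin{proof}
Let $m\ge m_\lambda$ and $s=(m+1)^{-3/4}$. By Duhamel's formula,
\[
 (U_{m+1}-U_m)(t,t')\psi=-i\lambda\int_{t'}^tU_{m+1}(t,\tau)\,(V^{m+1}-V^m)(\tau)\,U_m(\tau,t')\Pi_{m+1}\psi\,d\tau .
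\]
The middle factor has norm at most $Cm^2$ and acts only within the sectors $m-3\le N\le m+1$. On these sectors $e^{-sN}\le C\exp(-m^{1/4})$. Moreover $sN\le N^{1/4}$ on $\Pi_{m+1}\sH$. We apply Proposition \ref{weighted} to $U_m$ with the weight $e^{sN}$, and to $U_{m+1}$ without a weight. Since the difference takes values in $\Pi_{m+1}\sH$, we obtain
\[
 \|(N+1)^2(U_{m+1}-U_m)\psi\|\le CR\,m^4\exp\bigl(CR\log^2m-m^{1/4}\bigr)\|\psi\|_* .
\]
Summing over $m$ proves convergence and the first bound in \eqref{limitbounds}. For the second, start the telescoping sum at $m_\lambda$ and observe that
\[
 \|U_{m_\lambda}\|\le\exp(C\eps\log^2m_\lambda)\le e^{C|\lambda|},
\]
because $y\log^2(3y^{-4})$ is bounded for $0<y\le1$.

The convergence is locally uniform in $\lambda$, so the limit is holomorphic. It is uniform in $t$ in the norm of $D(N^2)$, so we may pass to the limit in the integrated equation. Proposition \ref{weighted} allows both signs of $s$, so the same argument applies to the adjoints.
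\end{proof}

For real $\lambda$ and small $\eps>0$, it is convenient to replace $U(t,t';\lambda-i\eps)$ by the bounded propagator
\[
 U^\eps(t,t')=U_m(t,t';\lambda-i\eps),\qquad m=\lceil\eps^{-5}\rceil .
\]
By the last two propositions, as $\eps\downarrow0$ we have, uniformly in the times,
\begin{equation}\label{almostcontraction}
 \|U^\eps\|\le1+o(1),\qquad\|(N+1)^2(U(\lambda-i\eps)-U^\eps)\psi\|\to0\quad\text{for }\psi\in\sA,
\end{equation}
and likewise for the adjoints. We can now prove our first main result.

\begin{theorem}[Borel summability]\label{summable}
Let $V$ be a stable interaction on a two-dimensional globally hyperbolic spacetime, represented in the Fock space of a quasifree Hadamard state. Let $\psi\in\sA$.
\begin{enumerate}
\item The Borel transform \eqref{borel} converges near $0$ and extends holomorphically to a neighbourhood of $[0,\infty)$. On this half-line it is $O(e^{\delta\tau})$ for every $\delta>0$.
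\item The Borel sum \eqref{laplace} equals $U(T,0;\lambda)\psi$ for all $\Im\lambda<0$. There is $\sigma=\sigma(V,\psi)$ such that, for $|\lambda|\le R$ and $n\ge0$,
\begin{equation}\label{remainder}
 \Bigl\|S(V;\lambda)\psi-\sum_{k<n}\frac{(-i\lambda)^k}{k!}T_k(V)\psi\Bigr\|\le C_{R,\psi}\,\sigma^nn!\,|\lambda|^n .
\end{equation}
\item For almost every real $\lambda$, of either sign, $S(V;\lambda-i\eps)$ converges strongly on $\sA$ to a contraction as $\eps\downarrow0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $0<s\le1/2$ with $\psi\in D(e^{2sN})$. The remainder after $n$ terms of the Dyson series for $U_m(T,0)\psi$ is
\[
 (-i\lambda)^n\int_{0<t_1<\dots<t_n<T}U_m(T,t_n)V^m(t_n)\cdots V^m(t_1)\psi\,dt_1\cdots dt_n .
\]
Estimate \eqref{scale} also holds for $V^m$. Using it $n$ times, with steps $s/n$, gives
\[
 \|e^{sN}V^m(t_n)\cdots V^m(t_1)\psi\|\le(Cn^2/s^2)^n\|e^{2sN}\psi\| .
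\]
Now $\|\xi\|_*\le C_s\|e^{sN}\xi\|$, the simplex has volume $T^n/n!$, and $n^{2n}/n!\le e^{2n}n!$. By \eqref{limitbounds}, for $m\ge m_\lambda$ the remainder is at most $C_{R,\psi}\sigma^nn!|\lambda|^n$, with $\sigma=CT/s^2$. Letting $m\to\infty$ proves \eqref{remainder} with $U(T,0;\lambda)$ in place of $S(V;\lambda)$.

In the variable $z=i\lambda$, the half-disc $\{\Im\lambda<0,\ |\lambda|\le R\}$ contains the disc $\Re(1/z)>1/R$. As $R\to\infty$ these discs exhaust the half-plane. Proposition \ref{sokal} therefore gives the first two statements.

The function $S(V;\lambda)\psi$ is bounded on every half-disc. By Fatou's theorem, which holds for functions valued in a Hilbert space, it has vertical limits at almost every real point. Apply this to a countable dense set of $\psi$ and use \eqref{almostcontraction} to obtain the third statement.
\end{proof}

The same proof gives the analogue of \eqref{remainder} for $S^\dagger(V;\lambda)=U^\dagger(T,0;\lambda)$. The use of Fatou's theorem to define real-time dynamics as a boundary value goes back to Nelson \cite{Nelson64}.

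The factor $n!$ in \eqref{remainder} cannot be improved. Suppose that $T_1(V)\Omega$ has a non-zero four-particle component, as it does in the Minkowski vacuum. Choose a unit vector $e\in\hh$ with $b=\ip{e^{\otimes4}}{T_1(V)\Omega}/\sqrt{4!}\ne0$. Only creation operators contribute to the $4n$-particle component of $T_n(V)\Omega$, so
\begin{equation}\label{divergence}
 \ip{e^{\otimes4n}}{T_n(V)\Omega}=b^n\sqrt{(4n)!}\,.
\end{equation}
Hence $\|T_n(V)\Omega\|/n!\ge|b|^nn!$, and the series diverges for every $\lambda\ne0$.

\section{Unitarity at positive coupling}\label{real}

The boundary values found above could lose probability. To rule this out we need a condition on the way the interaction is switched.

\begin{definition}\label{tame}
An interaction is \textbf{tame} if, in some splitting, $[0,T]$ can be divided into finitely many intervals, on each of which
\[
 g_n(t,x)=\alpha(t)f_n(t,x),\qquad|f_n|+|\partial_tf_n|\le Cf_4 .
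\]
Here $\alpha\ge0$ is monotone and $C^1$ on the closed interval, and the $f_n$ are bounded, compactly supported and $C^1$ in $t$.
\end{definition}

Tame interactions are stable. The definition includes $\int\alpha(t)\beta(x)p(t,x,\ph)\,dt\,dx$, where $\alpha$ is a piecewise monotone bump function, $\beta\ge0$ is a test function, and $p$ is a real quartic in $\ph$ with smooth coefficients and positive leading coefficient. Such cutoffs can equal $1$ on any given compact set.

In this section $V$ is tame. So is $\lambda V$ for $\lambda>0$, so it suffices to study the boundary point $\lambda=1$. Until Theorem \ref{unitary}, we work on an interval $[t_0,t_1]$ inside one of the intervals of Definition \ref{tame}, and assume that there
\begin{equation}\label{onesided}
 \dot\alpha\le C\alpha .
\end{equation}

\subsection{A bounded regularisation}

Choose a smooth, concave, non-decreasing function $\zeta_\kappa$ which is the identity on $(-\infty,\kappa]$ and constant on $[2\kappa,\infty)$. Put
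\[
 \tV_\kappa(t)=\zeta_\kappa(V_\kappa(t)).
\]
This is bounded and self-adjoint, and has the same negative part as $V_\kappa(t)$. Let $\tU_\kappa(t,t')$ be its unitary propagator. The operators $V_\kappa(t)$ and $V(t)$ are functions of the commuting fields at time $t$, and $|\tV_\kappa-V|\le|V_\kappa-V|+|\zeta_\kappa(V)-V|$. Hence
\begin{equation}\label{regconv}
 \tV_\kappa(t)\xi\to V(t)\xi,\qquad\|\tV_\kappa(t)\xi\|\le C\|(N+1)^2\xi\|\qquad\text{for }\xi\in D(N^2).
\end{equation}

Fix a coherent vector $\psi$. Write $\tU=\tU_\kappa(t,t_0)$, $\Psi=\tU\psi$ and $\langle A\rangle=\ip\Psi{A\Psi}$. Our aim is to bound $\langle|\tV_\kappa|\rangle$. Constants may depend on $\psi$, but not on $\kappa$ or $t$. By \eqref{onesided}, once $\alpha$ vanishes it remains zero, and so does $\tV_\kappa$. We may therefore restrict to times at which $\alpha>0$.

At such times, each weight $\int_{I_l}g_4\,dx$ is either always positive or always zero. Discarding the cells of weight zero, we have $\tV_\kappa(t)=G_t\bigl((\ph(t,\rho_l))_l\bigr)$, where $G_t$ is a smooth function of finitely many variables, constant outside a compact set and $C^1$ in $t$. By Fourier transformation, $\tV_\kappa(t)$ is a constant plus a rapidly convergent integral of Weyl operators. It follows that $\tV_\kappa$ and $\tU$ act boundedly on $D(N^{1/2})$, and that on this domain
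\begin{equation}\label{weylcalculus}
 [a(h),\tV_\kappa]=\sum_l\ip h{K_t\rho_l}\,\partial_lG_t,\qquad
 \frac{d\tV_\kappa}{dt}=\partial_tG_t+\frac12\sum_l\bigl\{\pi(t,c\rho_l),\partial_lG_t\bigr\},
\end{equation}
where the braces denote the anticommutator.

For $A\in\{\ph,\pi,\ph',J_\pm\}$, put $A^I=\tU^*A\tU$ and $u_A=A^I\psi-A\psi$, and abbreviate $u=u_\ph$. We suppress the time argument. The Heisenberg equations give
\begin{equation}\label{inhomogeneous}
 \dot u=cu_\pi,\qquad\dot u_\pi=(cu')'-qu-j,\qquad j=\sum_l\rho_l\,\tU^*(\partial_lG_t)\Psi,
\end{equation}
with zero data at $t_0$. The $\sH$-valued source $j$ is smooth in $x$, so $u$ and $u_\pi$ are too. By finite propagation speed they are supported in a compact subset of $\Sigma$ that is independent of $\kappa$ and $t$.

Choose a real $\theta\in C_c^\infty(\Sigma)$ equal to $1$ near that set. If $\Sigma=\R$, we regard $\supp\theta$ as part of a large circle, and take its length to be $2\pi$ to simplify the notation. Thus we can use Fourier series in both cases.

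\subsection{The energy estimate}

We measure quadratic quantities relative to the free evolution of $\psi$. Define
\[
 [A^2]=2\Re\ip{A\psi}{u_A}+\|u_A\|^2,\qquad[J^2]=[J_+^2]+[J_-^2].
\]
These are compactly supported distributions on $\Sigma$, since $u_A$ is smooth. If $f>0$ is smooth and $\vartheta=\theta\sqrt f$, then Parseval's identity gives
\begin{equation}\label{parseval}
 \int f[A^2]\,dx=\sum_{k\in\Z}\Bigl(\|A^I(\vartheta e_k)\psi\|^2-\|A(\vartheta e_k)\psi\|^2\Bigr).
\end{equation}
We control everything by the two non-negative quantities
\[
 H=\sum_\pm\sum_{k\in\Z}\|J^I_\pm(\theta e_{\pm|k|})\psi\|^2,\qquad
 Z=\sum_{k\in\Z}(1+k^2)^{-2}\|\ph^I(\theta e_k)\psi\|^2 .
\]
The first is finite by \eqref{annihilating}. The second is the square of the Sobolev norm of order $-2$ of $\theta\ph^I\psi$.

\begin{lemma}\label{inequalities}
Let $f$ be a smooth real function on $M$, and let $\delta>0$. Then
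\begin{align}
 &\int c[J^2]\,dx\ge C^{-1}H-C,\qquad\Bigl|\int f[J^2]\,dx\Bigr|\le C(H+1),\label{ineqJ}\\
 &|\dot Z|+\langle N\rangle\le C(H+Z+1),\label{ineqN}\\
 &\Bigl|\int f[\ph^2]\,dx\Bigr|\le\delta H+C_\delta(Z+1).\label{ineqphi}
\end{align}
\end{lemma}

\begin{proof}
\emph{The currents.} We use the symmetrisation argument familiar from quantum energy inequalities \cite{Fewster}. The operators $A(\vartheta e_k)$ and $A(\vartheta e_{-k})$ are mutually adjoint, and their commutator is a scalar, which is the same for $A^I$. So the summand in \eqref{parseval} is even in $k$. For $A=J_\pm$ we may therefore replace $k$ by $\pm|k|$, after which the negative terms are summable by \eqref{annihilating}. This shows that
\[
 \int[J^2]\,dx=H+O(1),\qquad\int f[J^2]\,dx\ge-C\quad\text{if }f>0\text{ on }\supp\theta .
\]
Applying the second statement to $c-C^{-1}$ and to $C\pm f$ proves \eqref{ineqJ}.

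\emph{Single modes.} The commutator of $J_\pm(\theta e_k)$ with its adjoint is $O(|k|)$, so $\|J_\pm^I(\theta e_k)\psi\|^2\le H+C|k|$ for all $k$. The same bound follows for $\pi^I$ and $(\ph')^I$. As $\dot\ph^I=c\pi^I$, and multiplication by $c$ is bounded on Sobolev spaces, we obtain the bound on $\dot Z$. Furthermore, $u$ vanishes on $\supp\theta'$, so
\[
 ik\,\ph^I(\theta e_k)\psi=-(\ph')^I(\theta e_k)\psi-\ph(\theta'e_k)\psi .
\]
The last term is bounded in $k$. The same computations apply to the free field. Writing $u(e_k)=\int ue_k\,dx$, we conclude that
\begin{equation}\label{modes}
 \|u(e_k)\|^2\le\frac{C(H+Z+1)}{1+|k|},\qquad\sum_{k\ge0}\|u_{J_\pm}(e_{\pm k})\|^2\le C(H+1).
\end{equation}

\emph{The particle number.} Let $\mathbf a:D(N^{1/2})\to\hh\otimes\sH$ be the map whose component along $h\in\hh$ is $a(h)$, so that $\langle N\rangle=\|\mathbf a\Psi\|^2$. The $\hh$-valued distribution $\ph\Omega$ solves \eqref{eom}. By \eqref{weylcalculus}, and then Green's identity for \eqref{inhomogeneous},
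\begin{align*}
 (1\otimes\tU^*)\mathbf a\Psi-\mathbf a\psi&=-i\int_{t_0}^t\!\int\ph\Omega\otimes j\,dx\,dt'\\
 &=i\sum_k\Bigl(\ph(\theta e_{-k})\Omega\otimes u_\pi(e_k)-\pi(\theta e_{-k})\Omega\otimes u(e_k)\Bigr).
\end{align*}
For $k\ge0$, substitute $\pi(\theta e_{-k})=J_-(\theta e_{-k})+ik\ph(\theta e_{-k})-\ph(\theta'e_{-k})$. Since $u_{J_+}(e_k)=u_\pi(e_k)-iku(e_k)$, the summand becomes
\[
 K_t(\theta e_{-k})\otimes u_{J_+}(e_k)-J_-(\theta e_{-k})\Omega\otimes u(e_k)+K_t(\theta'e_{-k})\otimes u(e_k).
\]
We sum each term over $k\ge0$. The first sum has norm at most $C(H+1)^{1/2}$, by \eqref{modes} and the boundedness of $K_t$ on $L^2$. The second is at most $C(H+Z+1)^{1/2}\sum(1+k)^{-3/2}$, by \eqref{annihilating} and \eqref{modes}. The third is $K_t\otimes1$ applied to $\theta'\sum_{k\ge0}u(e_k)e_{-k}$. The kernel of this half-sum is smooth off the diagonal, and $\theta'$ and $u$ have uniformly separated supports. So this function is bounded in $L^2$ by a multiple of the Sobolev norm of order $-2$ of $u$, which is at most $C(Z+1)^{1/2}$. The terms with $k<0$ are treated in the same way, with $J_+$ and $J_-$ exchanged. This proves \eqref{ineqN}.

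\emph{The field.} By linearity we may take $f>0$ and use \eqref{parseval}. The terms with $|k|\le\Lambda$ contribute at most $C_\Lambda(Z+1)$. The rest is the difference of the expectations, in $\Psi$ and in $\psi$, of
\[
 \sum_{|k|>\Lambda}{:}\ph(\vartheta e_{-k})\ph(\vartheta e_k){:}\,.
\]
This form is bounded by $C\nu_\Lambda(N+1)$, where $\nu_\Lambda$ is the Hilbert--Schmidt norm of the compression of $\vartheta\Gamma_t\vartheta$ to the modes $|k|>\Lambda$. By Lemma \ref{freefield}, that kernel depends continuously on $t$ in $L^2$, so $\nu_\Lambda\to0$ uniformly. Taking $\Lambda$ large and using \eqref{ineqN} proves \eqref{ineqphi}.
\end{proof}

\begin{prop}\label{energy}
If \eqref{onesided} holds and $\psi$ is coherent, then $\langle|\tV_\kappa(t)|\rangle$ is bounded, uniformly in $\kappa$ and $t\in[t_0,t_1]$.
\end{prop}

\begin{proof}
Put
\[
 E=\int\Bigl(\frac c4[J^2]+\frac q2[\ph^2]\Bigr)dx+\langle\tV_\kappa\rangle .
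\]
Differentiate using \eqref{eom}, \eqref{weylcalculus} and \eqref{inhomogeneous}. The source contributes $-\Re\int\ip j{c\pi^I\psi}\,dx$ to the derivative of the integral, and this cancels the anticommutator in \eqref{weylcalculus}. What remains is
\begin{equation}\label{energyidentity}
 \dot E=\int\Bigl(\frac{\dot c}4[J^2]+\frac{\dot q}2[\ph^2]\Bigr)dx+\langle\partial_tG_t\rangle .
\end{equation}

We have $\partial_tG_t=\zeta_\kappa'(V_\kappa)\,\partial_tV_\kappa$, where $\partial_tV_\kappa$ is the derivative of the polynomial at fixed values of the fields. It is the regularised Wick polynomial with coefficients $\partial_tg_n-\binom{n+2}2g_{n+2}\,\partial_t\gamma_\kappa$. For a constant $b$, the coefficients of $W=bV_\kappa-\partial_tV_\kappa$ are therefore
\[
 (b\alpha-\dot\alpha)f_n+O(\alpha f_4),
\]
with an error bounded independently of $b$ and $\kappa$. By \eqref{onesided} we can fix $b$ so large that these coefficients are stable, uniformly in $\kappa$. Lemma \ref{nelson} then gives $W_-\le N+C$. Since $0\le\zeta_\kappa'\le1$, and $y\zeta_\kappa'(y)\le\zeta_\kappa(y)$ by concavity,
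\[
 \partial_tG_t=\zeta_\kappa'(V_\kappa)(bV_\kappa-W)\le b\tV_\kappa+W_-\le b\tV_\kappa+N+C .
\]
Put $Y=H+Z+\langle|\tV_\kappa|\rangle+1$. Then \eqref{energyidentity} and Lemma \ref{inequalities} give $\dot E\le CY$ and $\dot Z\le CY$.

For a lower bound, Lemma \ref{nelson} gives $\langle\tV_\kappa\rangle\ge\langle|\tV_\kappa|\rangle-2\delta\langle N\rangle-C_\delta$. Combine this with Lemma \ref{inequalities}, taking $\delta$ small. For a sufficiently large constant $b'$ we obtain
\[
 E+b'(Z+1)\ge C^{-1}Y .
\]
At $t_0$ we have $u=u_\pi=0$, so the left side is bounded there by \eqref{regconv}. Gr\"onwall's inequality now bounds $Y$.
\end{proof}

\subsection{The boundary value}

We now compare the regularised evolution with the one at complex coupling.

\begin{prop}\label{isometry}
If \eqref{onesided} holds, then $U^\eps(t_1,t_0)$ as $\eps\downarrow0$, and $\tU_\kappa(t_1,t_0)$ as $\kappa\to\infty$, converge strongly to the same isometry.
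\end{prop}

\begin{proof}
Let $\chi\in\sA$, and let $\xi$ be either of the functions
\[
 \xi_+(t)=U(t,t_0;1-i\eps)\chi,\qquad\xi_-(t)=U^\dagger(t_1,t;1-i\eps)\chi .
\]
They solve $\dot\xi_\pm=-(i\pm\eps)V\xi_\pm$, so $\frac d{dt}\|\xi_\pm\|^2=\mp2\eps\ip{\xi_\pm}{V\xi_\pm}$. Their norms are bounded uniformly in $\eps$, whence
\[
 \Bigl|\int\ip\xi{V\xi}\,dt\Bigr|\le C/\eps .
\]
Also $\|N\xi\|\le C\eps^{-5}$, by \eqref{almostcontraction} and because $U^\eps$ acts non-trivially only on $N\le\lceil\eps^{-5}\rceil$. Write $|\tV_\kappa|=\tV_\kappa+2(V_\kappa)_-$. Then \eqref{regconv} and Lemma \ref{nelson} with $\delta=\eps^5$ give
\begin{equation}\label{dissipation}
 \limsup_{\kappa\to\infty}\int\ip\xi{|\tV_\kappa|\xi}\,dt\le C/\eps .
\end{equation}

Let $\psi$ be coherent and $\Psi_\kappa(t)=\tU_\kappa(t,t_0)\psi$. Then
\[
 \frac d{dt}\ip{\xi_\pm}{\Psi_\kappa}=(i\mp\eps)\ip{(V-\tV_\kappa)\xi_\pm}{\Psi_\kappa}\mp\eps\ip{\tV_\kappa\xi_\pm}{\Psi_\kappa}.
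\]
For fixed $\eps$, the integral of the first term tends to zero by \eqref{regconv}. To the second we apply the Cauchy--Schwarz inequality for $|\tV_\kappa|$, then \eqref{dissipation} and Proposition \ref{energy}. The result is
\begin{equation}\label{duality}
 \limsup_{\kappa\to\infty}\bigl|\ip{\xi(t_1)}{\Psi_\kappa(t_1)}-\ip{\xi(t_0)}\psi\bigr|\le C\sqrt\eps .
\end{equation}

For $\xi=\xi_-$, this compares $\ip\chi{\tU_\kappa(t_1,t_0)\psi}$, which is independent of $\eps$, with $\ip\chi{U(t_1,t_0;1-i\eps)\psi}$, which is independent of $\kappa$. Both must therefore converge, and to the same limit. By density and \eqref{almostcontraction}, $\tU_\kappa(t_1,t_0)$ and $U^\eps(t_1,t_0)$ converge weakly to one contraction $U^0$.

Now take $\xi=\xi_+$ in \eqref{duality} and let $\eps\downarrow0$. This gives $\ip{U^0\chi}{U^0\psi}=\ip\chi\psi$, so $U^0$ is an isometry. Weak convergence to an isometry, by operators of norm at most $1+o(1)$, is strong convergence.
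\end{proof}

Let us say that a stable interaction is \textbf{unitary at} $\lambda\in\R$ if $S(V;\lambda-i\eps)$ converges strongly on $\sA$ to a unitary operator as $\eps\downarrow0$. We denote this operator by $S_\lambda(V)$. The notion does not refer to a splitting, since the Borel sum does not.

\begin{theorem}[Unitarity]\label{unitary}
A tame interaction $V$ is unitary at every $\lambda>0$. Moreover, $S_\lambda(V)$ is the strong limit of the regularised evolutions $\tU_\kappa(T,0)$ of the interaction $\lambda V$.
\end{theorem}

\begin{proof}
Take $\lambda=1$ and consider one interval $[t_0,t_1]$ from Definition \ref{tame}. If $\alpha$ is non-increasing or strictly positive there, then Proposition \ref{isometry} applies. Otherwise $\alpha$ is non-decreasing. After discarding an interval on which it vanishes, we may assume that $\alpha>0$ on $(t_0,t_1]$. Proposition \ref{isometry} then applies on $[t,t_1]$ for every $t>t_0$. For $\psi\in\sA$, the integrated equations give
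\[
 \|(U^\eps(t,t_0)-1)\psi\|+\|(\tU_\kappa(t,t_0)-1)\psi\|\le C(t-t_0)\|(N+1)^2\psi\|,
\]
uniformly in $\kappa$ and small $\eps$. Letting $t\downarrow t_0$ extends the conclusion of the proposition to $[t_0,t_1]$.

Composing over the finitely many intervals, $U^\eps(T,0)$ and $\tU_\kappa(T,0)$ converge strongly to one isometry $S$. The whole argument can also be run backwards in time, from a coherent vector at the final time, with \eqref{onesided} replaced by $\dot\alpha\ge-C\alpha$ and $W$ by $bV_\kappa+\partial_tV_\kappa$. So the adjoints converge strongly to an isometry as well. This is $S^*$, and hence $S$ is unitary.
\end{proof}

The bound \eqref{remainder} passes to the limit, so \eqref{formalS} is also the asymptotic expansion of $S_\lambda(V)$ as $\lambda\downarrow0$.

As an example, take the massive vacuum on Minkowski space, with free Hamiltonian $H_0$, and $V=\int_0^T\!\int\beta(x)\ph^4\,dx\,dt$ with a test function $\beta\ge0$. For the interaction $\lambda V$ we have $\tU_\kappa(T,0)=e^{iTH_0}e^{-iT(H_0+\tV_\kappa(0))}$. By \eqref{regconv}, these Hamiltonians converge to $H_0+\lambda V(0)$ on $\bigcap_nD(H_0^n)$, where that operator is essentially self-adjoint \cite{GJ}. Hence
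\[
 S_\lambda(V)=e^{iTH_0}e^{-iT(H_0+\lambda V(0))}\qquad\text{for every }\lambda>0 .
\]
So the perturbation series determines the Glimm--Jaffe dynamics at all couplings.

\section{Causal factorisation and local algebras}\label{nets}

A Borel sum is determined by its series, so formal identities pass to the sums. We use this to obtain the structural properties of the $S$-matrix. In this section $\lambda>0$ is fixed, and we write $S=S_\lambda$.

\begin{theorem}[Causal factorisation]\label{causal}
Let $Q$ be a measurable past set. Let $F$ be an interaction that vanishes outside $Q$, and $G$ one that vanishes on $Q$. If $V$, $V+F$ and $V+G$ are unitary at $\lambda$, then so is $V+F+G$, and
\[
 S(V+F+G)=S(V+G)\,S(V)^{-1}\,S(V+F).
\]
\end{theorem}

\begin{proof}
At each point, $V+F+G$ agrees with $V+F$ or with $V+G$, so it is stable. Let $W$ be any stable interaction and $\chi,\psi\in\sA$. For $\Im\mu<0$ we claim that
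\[
 \ip\chi{S(W;\mu)\psi}=\ip{S^\dagger(W^+;\mu)\chi}{S(W^-;\mu)\psi}.
\]
Both sides are holomorphic in $\mu$. Both satisfy bounds of the form \eqref{remainder}, since $k!(n-k)!\le n!$. They have the same series by \eqref{formalfactor}, so Proposition \ref{sokal} proves the claim.

Write $S^\eps(W)$ for the operator $U^\eps(T,0)$ of $W$, in one fixed splitting. By \eqref{almostcontraction}, $S^\eps(W)-S^\eps(W^+)S^\eps(W^-)\to0$ weakly. If $W$ is unitary at $\lambda$, then the product converges weakly, and hence strongly, to $S(W)$. Abbreviate
\[
 A=S^\eps(V^+),\quad A_G=S^\eps(V^++G),\quad B=S^\eps(V^-),\quad B_F=S^\eps(V^-+F).
\]
Let $\psi$ be a unit vector and $\psi'=S(V)^{-1}S(V+F)\psi$. Then $AB_F\psi$ and $AB\psi'$ converge to the same unit vector. If $\xi$ is $B_F\psi$ or $B\psi'$, then $\|A\xi\|\to1$, while $\|A\|$ and $\|\xi\|$ are at most $1+o(1)$. Hence
\[
 \|A^*A\xi-\xi\|^2=\|A^*A\xi\|^2-2\|A\xi\|^2+\|\xi\|^2\to0 .
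\]
It follows that $B_F\psi-B\psi'\to0$, and so
\[
 \lim A_GB_F\psi=\lim A_GB\psi'=S(V+G)\psi' .
\]
Thus $S^\eps(V+F+G)$ converges weakly to the stated unitary, and therefore strongly.
\end{proof}

For an open set $O\subset M$, let $\mathfrak M(O)$ be the von Neumann algebra generated by the free Weyl operators $e^{i\ph(f)}$ with $\supp f\subset O$. Any other Hadamard two-point function has the form $\Delta^++w$ with $w$ smooth. The corresponding change of Wick ordering replaces $V$ by $V^w$, obtained by applying $\exp(\frac12w(p,p)\partial_\ph^2)$ to the density of $V$ at each point $p$. This preserves tameness.

\begin{prop}
If $V$ is tame and $\supp V\subset O$, then $S(V)\in\mathfrak M(O)$. Any normal isomorphism onto the corresponding algebra of a second quasifree Hadamard state, which matches the Weyl operators, maps $S(V)$ to $S(V^w)$.
\end{prop}

\begin{proof}
For large $\kappa$, the operators $\tV_\kappa(t)$ are bounded functions of fields localised in $O$. So $\tU_\kappa(T,0)\in\mathfrak M(O)$, and the first claim follows from Theorem \ref{unitary}.

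Relative to the second state, the same polynomial $V_\kappa(t)$ is the regularisation of an interaction whose coefficients differ from those of $V^w$ by $O(\kappa^{-1})g_4$. These interactions satisfy Definition \ref{tame} with the same $\alpha$ and with constants independent of $\kappa$. So \eqref{regconv}, Lemma \ref{nelson} and Proposition \ref{energy} hold for them, and the proof of Theorem \ref{unitary} shows that the images of $\tU_\kappa(T,0)$ converge to $S(V^w)$.
\end{proof}

Finally, we carry out the algebraic adiabatic limit of \cite{BF} with these unitaries. Fix a splitting and a real quartic $p(t,x,\ph)$ with smooth coefficients and positive leading coefficient. Given a compact set $K\subset[t_0,t_1]\times\Sigma$, choose cutoffs $\alpha,\beta$ as after Definition \ref{tame}, with $\alpha=1$ on $[t_0,t_1]$ and $\beta=1$ on the projection to $\Sigma$ of $J^-(K)\cap\{t\ge t_0\}$. Put $V=\int\alpha\beta p$. If $F$ is an interaction of degree at most three, with smooth coefficients supported in $K$, then $V+F$ is tame. So the relative $S$-matrix
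\[
 S_V(F)=S(V)^{-1}S(V+F)
\]
is unitary. For $O\subset K$, let $\mathfrak A(O)$ be the $C^*$-algebra generated by those with $\supp F\subset O$.

\begin{corollary}
A change of the cutoffs conjugates all the $S_V(F)$ by one unitary. For every $\lambda>0$, the algebras $\mathfrak A(O)$ therefore define an isotonous net over the relatively compact regions of $M$. The algebras of spacelike separated regions commute.
\end{corollary}

\begin{proof}
Let $V_<$ and $V_\ge$ be the parts of $V$ before and after $t_0$. Both are tame, and
\[
 S_V(F)=S(V_<)^{-1}S_{V_\ge}(F)\,S(V_<).
\]
Two choices of $V_\ge$ agree on $J^-(K)$. Theorem \ref{causal}, with $Q=J^-(K)$ and $G$ their difference, shows that they give the same $S_{V_\ge}(F)$. Cutoffs chosen for a larger set and time interval are also admissible for $K$, so we can take the inductive limit. If $F$ and $G$ have spacelike separated supports, then Theorem \ref{causal} applies in both orders, and $S_V(F)S_V(G)=S_V(F+G)=S_V(G)S_V(F)$.
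\end{proof}

\section{Conclusions and outlook}\label{outlook}

For quartic interactions in two dimensions, nothing is lost by working with formal power series. The time-ordered products determine unitary, causal $S$-matrices at every positive coupling, through the explicit formulae \eqref{borel} and \eqref{laplace}. The natural domain of the summation is a half-plane that has the physical couplings on its edge.

Borel summability needed no regularity of the coupling function, whereas unitarity needed tameness. Some restriction is to be expected, because the classical equation can blow up for a smooth non-negative coupling. Let $y$ be a smoothed zigzag function with $y(s+1)=-2y(s)$, $yy''\le0$, and $y''=0$ near the zeros of $y$. For $t<0$ put $s=1/|t|$. Then $\ph=y(s)/s$ is unbounded as $t\uparrow0$ and solves $\ddot\ph+g\ph^3=0$, where $g=-s^6y''/y^3\ge0$ vanishes to infinite order at $t=0$. We have not determined the largest class of interactions that are unitary. Nor have we decided whether the contractions that Theorem \ref{summable} gives at negative coupling actually lose probability.

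The restriction to degree four is essential for ordinary Borel summation. In degree $d$, the right side of \eqref{divergence} becomes $b^n\sqrt{(dn)!}$, so for $d\ge5$ and $b\ne0$ the series \eqref{borel} with $\psi=\Omega$ has radius of convergence zero.

We have summed the $S$-matrix and then formed interacting observables from the sums. We do not claim that the series for $S_V(F)$ is itself Borel summable, since its two factors are summable in opposite half-planes.

The main open problem is to go beyond two dimensions. In three dimensions the lower bound of the regularised interaction grows as a power of the cutoff, and the interaction is no longer an operator at sharp times. Proposition \ref{weighted} would have to be replaced by an estimate that exploits averaging in time.

\appendix
\section{Technical details on the free field}\label{appendix}

\begin{proof}[Proof of Lemma \ref{freefield}]
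At equal times, $d^+$ and $d^-$ are smooth non-vanishing multiples of $x-y$, of opposite signs. The sum of the logarithms in \eqref{hadamard} is then $2\log|x-y|$ plus a smooth function, so
\[
 \Gamma_t=-\frac1{2\pi}\bigl(1+(x-y)^2r_1\bigr)\log|x-y|+r_2 .
\]
Here and below the $r_i$ are smooth in $(t,x,y)$. Off the diagonal $\Gamma_t$ is smooth. This gives the three bounds. Reality and symmetry follow from the vanishing of the equal-time commutator.

The current $J_\pm$ is a smooth multiple of $\partial\ph/\partial x^\pm$. Apply this derivative to both arguments of \eqref{hadamard}. Every term arising from $d^+d^-r$ retains the factor $d^\mp$, multiplied by at worst a logarithm or $(d^\pm-i0)^{-1}$. Near the diagonal, the equal-time two-point function of $J_\pm$ is therefore
\[
 r_3\,(x-y\mp i0)^{-2}+r_4\,(x-y)\log|x-y|+r_5 .
\]
To compute $\|J_\pm(t,\vartheta e_{\pm k})\Omega\|^2$, pair this with $e^{\mp ik(x-y)}$ times a test function. As $k\to+\infty$, the first and third terms decay rapidly, and the second is $O(k^{-2})$. This proves \eqref{annihilating} for $\Omega$. Passing to a coherent vector shifts $J_\pm$ by a smooth function, whose contribution also decays rapidly.
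\end{proof}

\begin{proof}[Proof of Lemma \ref{wick}]
We work on a compact subset $I$ of $\Sigma$. For $\kappa'\ge\kappa$, the function $\Gamma^{\kappa\kappa'}(x,y)=\ip{h_\kappa(t,x)}{h_{\kappa'}(t,y)}$ is an average of $\Gamma_t$ over points within $C/\kappa$ of $(x,y)$, with density at most $\kappa$ in the first variable. By Lemma \ref{freefield}, it is $O(\log\kappa)$ and has bounded time derivative. For $|x-y|\ge C/\kappa$ it differs from $\Gamma_t$ by at most $C/(\kappa|x-y|)$. Hence
\begin{equation}\label{Lfour}
 \|\Gamma^{\kappa\kappa'}-\Gamma_t\|_{L^4(I^2)}\le C\kappa^{-1/4}\log\kappa\le C\kappa^{-1/5}.
\end{equation}
The kernels $v_n^\kappa=\int g_nh_\kappa^{\otimes n}\,dx$ satisfy
\[
 \ip{v_n^\kappa}{v_n^{\kappa'}}=\iint g_n(t,x)g_n(t,y)\,\Gamma^{\kappa\kappa'}(x,y)^n\,dx\,dy .
\]
For $n\le4$, H\"older's inequality and \eqref{Lfour} show that they are bounded and that $\|v_n^\kappa-v_n^{\kappa'}\|\le C\kappa^{-1/10}$. A Wick monomial of degree $n$ with kernel $v$ is bounded relative to $(N+1)^{n/2}$, with bound $C\|v\|$. This proves \eqref{Nestimate}.

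Define $k_\kappa(t):L^2(I)\to\hh$ by $f\mapsto\int fh_\kappa(t,x)\,dx$. The fourth Schatten norm satisfies $\|k\|_4^2=\|k^*k\|_2$. By \eqref{Lfour}, $k_\kappa(t)$ is bounded in this norm, and $\|k_{2\kappa}(t)-k_\kappa(t)\|_4\le C\kappa^{-1/10}$. The function $\ip{h_\kappa(t,x)}{h_\kappa(t',y)}$ is the kernel of $k_\kappa(t)^*k_\kappa(t')$. So it changes by $O(\kappa^{-1/10})$ in $L^2$ when $\kappa$ is doubled, and it is $O(\log\kappa)$ pointwise. By interpolation it converges in every $L^r$ with $r<\infty$. Its limit as a distribution is $\Delta^+$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nelson}]
The first bound follows from the algebraic identity \eqref{rescaled}. For the second, fix $t$. Since $\Gamma_t$ is real, there is a conjugation of $\hh$ that fixes $K_tf$ for real $f$. It identifies $\sH$ with $L^2(\mu)$ for a Gaussian measure $\mu$, on which the fields at time $t$ act by multiplication.

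Polynomials $G$ of degree at most four satisfy $\|G\|_r\le(r-1)^2\|G\|_2$ for $r\ge2$ \cite{Simon74}. By Chebyshev's inequality, $\mu(|G|>1)\le C\exp(-\|G\|_2^{-1/2}/C)$. Apply this to $G=V_\kappa(t)-V_{\kappa'}(t)$ for $2\le\kappa'\le\kappa$, using \eqref{Nestimate}. We find
\[
 \mu\bigl(V_\kappa(t)_->C\log^2\kappa'+1\bigr)\le C\exp\bigl(-(\kappa')^{1/20}/C\bigr).
\]
This also holds for $\kappa'>\kappa$, as the set is then empty. Hence $\mu(V_\kappa(t)_->y)\le C\exp(-e^{\sqrt y/C}/C)$. Integrating, and splitting the integral at $y=C\log^2r$, gives
\[
 \log\int e^{rV_\kappa(t)_-}\,d\mu\le Cr\log^2r\qquad\text{for }r\ge2 .
\]
Gross's logarithmic Sobolev inequality \cite{Gross} implies $G\le N+\frac12\log\int e^{2G}d\mu$ for every bounded real function $G$. Taking $G=V_\kappa(t)_-/\delta$ proves the lemma.
\end{proof}

\end{document}
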